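\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem,microtype}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate]{itemsep=2pt,topsep=5pt}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Tp}{\mathcal T}
\newcommand{\bk}{\mathbf k}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\Addr}{Addr}
\DeclareMathOperator{\Dec}{Dec}

\title[Conjugacy for minimal subshifts and dimension]{The Borel complexity of conjugacy\\for minimal subshifts increases with dimension}
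\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that, for every $d\geq1$, conjugacy of minimal $\Z^d$-subshifts lies strictly below conjugacy of minimal $\Z^{d+1}$-subshifts under Borel reducibility. The increase already occurs among free, uniquely ergodic Toeplitz subshifts of zero entropy. For the lower bound, we store a $d$-dimensional configuration in a Toeplitz array with one more dimension, so that every reversible cellular automaton induces a conjugacy. For the upper bound, we show that a comparable encoding in dimension $d$ would allow a single pattern to reveal information about its subshift in proportion to its volume. The affinity of entropy excludes this.
\end{abstract}
\maketitle

\section{Introduction}

Let $d\geq1$ and let $A$ be a finite subset of $\N=\{0,1,2,\ldots\}$. The group $\Z^d$ acts on $A^{\Z^d}$ by $(\sigma^ux)(z)=x(z+u)$. A \emph{$\Z^d$-subshift} is a nonempty closed invariant subset of such a space. It is \emph{minimal} if it contains no smaller subshift, and \emph{free} if all its points have trivial stabilizer. We call $Y$ a \emph{factor} of $X$ if a continuous equivariant map carries $X$ onto $Y$. The two subshifts are \emph{conjugate} if this map can be chosen bijective. Write $\Min_d$ for the standard Borel space of minimal $\Z^d$-subshifts over all finite alphabets, and $\cong_d$ for conjugacy on this space. We determine how the complexity of $\cong_d$ depends on $d$.

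Let $E$ and $F$ be equivalence relations on Borel spaces. A Borel map $f$ is a \emph{homomorphism} from $E$ to $F$ if
\[
 x\mathrel E x'\quad\Longrightarrow\quad f(x)\mathrel F f(x'),
\]
and a \emph{reduction} if the converse implication also holds. We write $E\leq_BF$ when a reduction exists, and $E<_BF$ when in addition $F\not\leq_BE$. A \emph{weak reduction} is a countable-to-one Borel homomorphism. All relations considered below have countable classes, so every reduction between them is a weak reduction. A countable Borel equivalence relation is \emph{universal} if every other one reduces to it. It is \emph{treeable} if its classes are the components of an acyclic Borel graph, and \emph{hyperfinite} if it is an increasing union of Borel equivalence relations with finite classes. Hyperfinite relations are treeable. The standard example is eventual equality $E_0$ on $2^{\N}$.

Without minimality, the complexity of conjugacy does not depend on the dimension.
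\begin{proposition}\label{prop:background}
For every $d\geq1$, conjugacy of arbitrary $\Z^d$-subshifts is a universal countable Borel equivalence relation \cite{Clemens,GJS}. The relation $E_0$ reduces to conjugacy of free minimal $\Z^d$-subshifts \cite{GJS}.
\end{proposition}

Gao, Jackson and Seward ask for the complexity of conjugacy on the free minimal subshifts of a given countable group \cite{GJS}. Our main result shows that the groups $\Z^d$ all have different answers.
\begin{theorem}\label{thm:main}
Conjugacy of minimal subshifts becomes strictly more complex with each dimension:
\[
 {\cong_1}\ <_B\ {\cong_2}\ <_B\ {\cong_3}\ <_B\ \cdots.
\]
\end{theorem}
In particular, the Borel degree of $\cong_d$ determines $d$, and no term of the sequence is universal.

We prove a sharper separation. Let $\Tp_d\subseteq\Min_d$ consist of the free, uniquely ergodic Toeplitz subshifts of zero entropy. Write $X\approx_dY$ if $X,Y\in\Min_d$ and each is a factor of the other. Subclasses of $\Min_d$ carry the relative Borel structure.
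\begin{theorem}\label{thm:separation}
For every $d\geq1$ there is a treeable countable Borel equivalence relation $F_d$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item There is an injective Borel homomorphism from $F_d$ to conjugacy on $\Tp_{d+1}$.
\item There is no weak reduction from $F_d$ to $\approx_d$.
\end{enumerate}
\end{theorem}
The relation $F_d$ is explicit. It is generated by $3d$ linear cellular automata of order two.

\begin{corollary}\label{cor:consequences}
The following hold.
\begin{enumerate}[label=(\roman*)]
\item Theorem~\ref{thm:main} remains true when the subshifts are required to have any fixed selection of the properties free, uniquely ergodic, Toeplitz, and zero entropy. In each case conjugacy may also be replaced by $\approx_d$.
\item For $d\geq2$, conjugacy is not treeable on a Borel subset of $\Tp_d$. In particular, $\cong_d$ is not hyperfinite.
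\item If $d'<d$, there is no weak reduction from $F_d$ to $F_{d'}$.
\end{enumerate}
\end{corollary}

\subsection{Earlier bounds and the role of the group}

For minimal homeomorphisms in general, the classification degrees are now known. Deka, Garc\'ia-Ramos, Kasprzak, Kunde and Kwietniak show that conjugacy of Cantor minimal systems is not Borel \cite{DGKKK}. Dai, Deng, Shi, Wu and Yang identify its degree, and then treat arbitrary compact spaces.
\begin{proposition}\label{prop:cantor}
Conjugacy of minimal homeomorphisms of the Cantor space is Borel bireducible with isomorphism of countable graphs \cite{DDSWY}. Conjugacy of minimal compact metrizable systems is Borel bireducible with the universal orbit equivalence relation of Polish group actions \cite{DDSWY2}.
\end{proposition}
The Cantor systems constructed in \cite{DDSWY} are inverse limits of minimal subshifts, and their complexity comes from the passage to the limit. Our starting point is the question left open there: how complex are the minimal subshifts themselves? The positive results so far concern special classes.
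\begin{proposition}\label{prop:symbolic}
Conjugacy of Toeplitz $\Z$-subshifts is not smooth \cite{ThomasToeplitz}. It is hyperfinite on the subshifts with separated holes \cite{Kaya}, which strengthens a theorem of Sabok and Tsankov \cite{SabokTsankov}. Conjugacy of minimal $\Z$-subshifts of finite rank is also hyperfinite \cite{FiniteRank}. For a nonamenable residually finite group $G$, conjugacy of Toeplitz $G$-subshifts is not hyperfinite \cite{SabokTsankov}.
\end{proposition}

The closest earlier results are two reported in the introduction of \cite{FiniteRank}. Deka and Kwietniak have proved that $\cong_1$ is not universal, and Frisch has claimed that $\cong_2$ is not hyperfinite. We know these statements only through that account and do not use them. They follow from Theorem~\ref{thm:main} and Corollary~\ref{cor:consequences}(ii), respectively. Even together they do not separate two dimensions.

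Orbit equivalence behaves quite differently. Every free minimal $\Z^d$-action on the Cantor space is orbit equivalent to a $\Z$-action \cite{GMPS}, so the orbit relation of such an action retains no trace of $d$.

\subsection{Hierarchies of countable relations}

The model for Theorem~\ref{thm:main} is the following theorem of Thomas.
\begin{proposition}\label{prop:thomas}
For every $n\geq1$, isomorphism of torsion-free abelian groups of rank $n$ lies strictly below isomorphism of torsion-free abelian groups of rank $n+1$ under Borel reducibility \cite{ThomasRank}.
\end{proposition}
Its proof, like the work of Adams and Kechris \cite{AdamsKechris} on which it builds, uses cocycle superrigidity. Our separation uses a growth rate instead. It measures how much information about a parameter can be recovered from one finite pattern. For this reason the separating relations can be taken treeable. Hjorth proved that there are continuum many treeable relations of distinct complexity \cite{HjorthTreeable}. Corollary~\ref{cor:consequences}(iii) gives an infinite family of explicit algebraic examples.

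\subsection{Proof strategy}

For the lower bound, we store a configuration $x\in A^{\Z^d}$ in a Toeplitz array on $\Z^{d+1}$. Each value $x(a)$ is copied along a periodic set whose density decreases with $|a|$. Every copy of $x(a)$ lies within a fixed distance of copies of its neighbours, so a cellular automaton can be executed on all copies at once by a block code. The extra dimension makes the total density finite. A computation with $2$-adic valuations gives the stronger conclusion that each site holds boundedly many values. Protecting earlier symbols by greater redundancy is the idea behind priority encoding \cite{ABELS}, and the dyadic layout is of the kind introduced by Robinson \cite{Robinson}.

For the upper bound, suppose that $\omega\mapsto X_\omega$ is a weak reduction of $F_d$ into dimension $d$. By minimality, one large pattern of $X_\omega$ determines all its small patterns. Outside a set of small measure, these determine the block codes leading to the subshifts assigned to the neighbours of $\omega$. We can therefore follow a path in the orbit of $\omega$ using a single pattern, provided that the path avoids the exceptional set. Nonamenability supplies enough such paths to read $n^d$ independent coordinates of $\omega$ from a pattern of side $O(n)$. On the other hand, in any random family of $\Z^d$-subshifts, some pattern of side $n$ is shared with probability $e^{-o(n^d)}$. These two estimates are incompatible.

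The use of paths along which a reduction is described by finite data goes back to Hjorth's work on modular actions \cite{HjorthDye}. The growth rate used here is in the spirit of the slow entropy of Katok and Thouvenot \cite{KatokThouvenot}.

Section~\ref{sec:prelim} fixes the parameters and proves the estimate on shared patterns. Section~\ref{sec:linear} defines $F_d$. Section~\ref{sec:toeplitz} gives the Toeplitz construction, and Section~\ref{sec:recovery} proves the upper bound and completes the argument.

\section{Parameters and shared patterns}\label{sec:prelim}

\subsection{Languages and block codes}

We write $|z|$ for the maximum norm and put $B_n=\{z\in\Z^d:|z|\leq n\}$. For a subshift $X$, let
\[
 L_n(X)=\{x|_{B_n}:x\in X\}.
\]
These finite sets determine $X$, and the maps $X\mapsto L_n(X)$ generate the Borel structure on the space of subshifts. A subshift is minimal exactly when
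\begin{equation}\label{eq:recurrence}
 (\forall m)(\exists R)\quad
 \text{every pattern in $L_R(X)$ contains a translate of every pattern in $L_m(X)$.}
\end{equation}

A \emph{block code} of radius $r$ is a function $c:A^{B_r}\to\N$ with $A\subseteq\N$ finite. It acts on configurations by $c(x)(z)=c((\sigma^zx)|_{B_r})$, and in the same way it sends patterns on $B_{n+r}$ to patterns on $B_n$. By the Curtis--Hedlund--Lyndon theorem, every continuous equivariant map between subshifts is given by a block code. There are countably many codes. The condition $c[X]=Y$ is Borel, since it says that $c[L_{n+r}(X)]=L_n(Y)$ for all $n$. The condition that two codes are mutually inverse on $X$ and $Y$ is Borel for the same reason. Thus $\cong_d$ and $\approx_d$ are countable Borel equivalence relations.

We use the following standard facts about treeability.
\begin{proposition}\label{prop:treeable}
A countable Borel equivalence relation that is contained in a treeable one, or that reduces to a treeable one, is treeable \cite{JKL}. If $\Gamma$ is a countable nonamenable group, then the orbit relation of a free probability-preserving Borel action of $\Gamma\times\Z$ is not treeable \cite{Gaboriau}.
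\end{proposition}
It follows that $E$ is treeable whenever it has a weak reduction $f$ to a treeable relation $F$. Indeed, $(f\times f)^{-1}(F)$ is a countable Borel equivalence relation that contains $E$ and reduces to $F$.

\subsection{Toeplitz arrays}

A function $y$ on $\Z^d$, with any set of values, is \emph{Toeplitz} if every site belongs to a coset of a finite-index subgroup on which $y$ is constant. We call $y$ \emph{dyadically regular} if the following hold.
\begin{enumerate}[label=(\alph*)]
\item For every $z$ there is $M$ such that $y$ is constant on $z+2^M\Z^d$.
\item The proportion of cosets of $2^M\Z^d$ on which $y$ is constant tends to $1$ as $M\to\infty$.
\end{enumerate}
Both properties pass to $y'$ whenever $y'(z)$ is a fixed function of $(\sigma^zy)|_{B_r}$. A \emph{Toeplitz subshift} is the orbit closure of a Toeplitz array with finitely many values.
\begin{proposition}\label{prop:toeplitz}
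Every Toeplitz subshift is minimal. The orbit closure of a dyadically regular array with finitely many values is uniquely ergodic and has zero entropy \cite{Cortez}.
\end{proposition}
The second assertion holds because the array agrees with a periodic array outside a periodic set of arbitrarily small density.

\subsection{Shared patterns}

The next lemma is the only restriction on $d$-dimensional subshifts that we need besides \eqref{eq:recurrence}. Its main ingredient is Jacobs's formula for the entropy of a mixture \cite[Theorem~8.4]{Walters}. We include the proof of the required inequality.

\begin{lemma}\label{lem:shared}
Let $(\Omega,\nu)$ be a standard probability space, let $A$ be finite, and let $\omega\mapsto X_\omega$ be a Borel map into the subshifts of $A^{\Z^d}$. Put
\[
 m_N=\max_{P\in A^{B_N}}\nu\{\omega:P\in L_N(X_\omega)\}.
\]
Then $N^{-d}\log m_N\to0$ as $N\to\infty$.
\end{lemma}

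\begin{proof}
The invariant probability measures carried by a subshift form a nonempty compact set, and the relation ``$\mu$ is invariant and carried by $X$'' is closed. The uniformization theorem for Borel sets with compact sections \cite{Kechris} gives a Borel choice of an invariant measure $\mu_\omega$ on $X_\omega$. Put $\mu=\int\mu_\omega\,d\nu$.

For an invariant measure $\kappa$, write $\kappa(P)$ for the measure of the cylinder defined by $P$, and $H_N(\kappa)$ for the Shannon entropy of its marginal on $B_N$. By subadditivity, $H_N(\kappa)/|B_N|$ converges to its infimum $h(\kappa)$. Set
\[
 I_N=H_N(\mu)-\int H_N(\mu_\omega)\,d\nu.
\]
In the following sums, $P$ ranges over the patterns on $B_N$ with $\mu_\omega(P)>0$. These belong to $L_N(X_\omega)$. Jensen's inequality gives
\begin{equation}\label{eq:jensen}
 I_N=-\int\sum_P\mu_\omega(P)\log\frac{\mu(P)}{\mu_\omega(P)}\,d\nu
 \ \geq\ -\log\int\sum_P\mu(P)\,d\nu
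 \ \geq\ -\log m_N\ \geq\ 0.
\end{equation}
By bounded convergence, $I_N/|B_N|$ tends to $h(\mu)-\int h(\mu_\omega)\,d\nu$. It remains to show that this limit is not positive.

Fix $M$. Entropy is uniformly continuous on the simplex of distributions on $A^{B_M}$. We can therefore divide $\Omega$, up to a null set, into Borel sets $\Omega_1,\ldots,\Omega_J$ of positive measure such that the average $\mu_j$ of the measures $\mu_\omega$ over $\Omega_j$ satisfies
\[
 H_M(\mu_j)\leq H_M(\mu_\omega)+1\qquad(\omega\in\Omega_j).
\]
For every $N$ we have $H_N(\mu)\leq\log J+\sum_j\nu(\Omega_j)H_N(\mu_j)$. Dividing by $|B_N|$ and letting $N\to\infty$ yields
\[
 h(\mu)\leq\sum_j\nu(\Omega_j)h(\mu_j)
 \leq\sum_j\nu(\Omega_j)\frac{H_M(\mu_j)}{|B_M|}
 \leq\int\frac{H_M(\mu_\omega)+1}{|B_M|}\,d\nu.
\]
The right-hand side tends to $\int h(\mu_\omega)\,d\nu$ as $M\to\infty$.
\end{proof}

\section{Linear involutions and reduced paths}\label{sec:linear}

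We construct an action in which paths of length $O(n)$ read $n^d$ independent coordinates. The paths can be chosen to avoid any prescribed set of small measure.

\subsection{The separating relation}

Fix $d\geq1$ and a prime $q\geq\max\{5,3d\}$. For $i\in\F_q$, define a matrix over $\F_q[t^{\pm1}]$ by
\begin{equation}\label{eq:involution}
 S_i(t)=\begin{pmatrix}1&0\\ i&1\end{pmatrix}
 \begin{pmatrix}0&t\\ t^{-1}&0\end{pmatrix}
 \begin{pmatrix}1&0\\ -i&1\end{pmatrix}.
\end{equation}
Then $S_i(t)^2=I$. The coefficient of $t$ in $S_i(t)$ is $u_iv_i$, where $u_i$ is the column $(1,i)^{\mathsf T}$ and $v_i$ is the row $(-i,1)$. Note that $v_iu_{i'}=i'-i$. If $k\geq1$ and consecutive terms of $i_1,\ldots,i_k$ are distinct, it follows that
\begin{equation}\label{eq:leading}
 S_{i_k}(t)\cdots S_{i_1}(t)=c\,u_{i_k}v_{i_1}\,t^k+\text{terms of lower degree},
 \qquad c\ne0.
\end{equation}
The leading coefficient has rank one, and its first row is nonzero.

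Put
\[
 V=(\F_q^2)^{\otimes d}\oplus\F_q^2,\qquad \Omega=V^{\Z^d},
\]
and let $\nu$ be the uniform product measure on $\Omega$. A Laurent polynomial $M=\sum_aM_at_1^{a_1}\cdots t_d^{a_d}$ with coefficients in $\operatorname{End}(V)$ acts on $\Omega$ by
\[
 (M\omega)(z)=\sum_aM_a\,\omega(z+a).
\]
For $1\leq j\leq d$ and $i\in\{0,1,2\}$, define
\begin{equation}\label{eq:generators}
 s_{j,i}=\bigl(I\otimes\cdots\otimes S_i(t_j)\otimes\cdots\otimes I\bigr)\oplus S_{3(j-1)+i}(t_1),
\end{equation}
with $S_i(t_j)$ in the $j$th tensor position. Write $\Sigma_j=\{s_{j,0},s_{j,1},s_{j,2}\}$ and $\Sigma=\bigcup_j\Sigma_j$. Each $s\in\Sigma$ is an involution of $\Omega$ that commutes with the shift. It is also a continuous automorphism of the compact group $\Omega$, so it preserves $\nu$. The first summand in \eqref{eq:generators} will supply independent coordinates. The second makes the action essentially free.

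We list the letters of a word in their order of application. Thus $w=(s_1,\ldots,s_p)$ acts by $w\omega=s_p\cdots s_1\omega$. Its \emph{path from $\omega$} consists of the points $s_i\cdots s_1\omega$ for $0\leq i\leq p$. The word is \emph{reduced} if consecutive letters differ.

\begin{lemma}\label{lem:free}
Let $w$ be a reduced word over $\Sigma$ and let $u\in\Z^d$. Unless $w$ is empty and $u=0$, the fixed set of $\sigma^uw$ is null.
\end{lemma}
\begin{proof}
The $3d$ indices $3(j-1)+i$ are distinct in $\F_q$. If $w$ is nonempty, \eqref{eq:leading} shows that the matrix of $\sigma^uw$ on the second summand has a coefficient of rank one. It is therefore not the identity. The same is clear if $w$ is empty and $u\ne0$. Hence the fixed set lies in the kernel of a nonzero linear functional of finitely many coordinates, and in the kernels of all its translates. Infinitely many of these translates have disjoint supports, and each kernel has measure $1/q$.
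\end{proof}

Thus $\Sigma$ generates a free product $\Gamma_d$ of $3d$ groups of order two. Let $\Omega'\subseteq\Omega$ be the set of points with trivial stabilizer in $\Gamma_d\times\Z^d$. It is Borel, invariant and conull.

\begin{definition}\label{def:relation}
The relation $F_d$ is the orbit relation of $\Gamma_d$ on $\Omega'$.
\end{definition}
The edges $\{\omega,s\omega\}$, for $s\in\Sigma$, form an acyclic Borel graph on $\Omega'$. Hence $F_d$ is treeable.

\subsection{Combs and independent coordinates}

Let $e:\F_q^2\to\F_q$ be the first coordinate. Define $\varphi:\Omega\to\F_q$ by applying $e^{\otimes d}$ to the first component of $\omega(0)$. Write $[n]=\{1,\ldots,n\}$.

\begin{definition}\label{def:comb}
An \emph{$n$-comb} specifies a reduced word $w_{k_1\ldots k_{j-1}}$ of length $n$ over $\Sigma_j$ for every $j\in[d]$ and every $(k_1,\ldots,k_{j-1})\in[n]^{j-1}$. Its \emph{branch} $\gamma_{\bk}$, for $\bk=(k_1,\ldots,k_d)\in[n]^d$, consists of the first $k_1$ letters of $w_\varnothing$, followed by the first $k_2$ letters of $w_{k_1}$, and so on up to the first $k_d$ letters of $w_{k_1\ldots k_{d-1}}$.
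\end{definition}
Every branch has length at most $dn$.

\begin{lemma}\label{lem:independent}
For all sufficiently large $n$, there are at most $4^{n^d}$ $n$-combs. For every $n$-comb and all values $(b_{\bk})_{\bk\in[n]^d}$ in $\F_q$,
\begin{equation}\label{eq:independent}
 \nu\{\omega:\varphi(\gamma_{\bk}\omega)=b_{\bk}\text{ for all }\bk\in[n]^d\}=q^{-n^d}.
\end{equation}
\end{lemma}
\begin{proof}
An $n$-comb has $n+n^2+\cdots+n^d$ letters, with at most three choices for each. This proves the first assertion.

On the first summand, $\gamma_{\bk}$ acts as $M_1(t_1)\otimes\cdots\otimes M_d(t_d)$, where $M_j$ is a product as in \eqref{eq:leading} of length $k_j$. Consequently
\[
 \varphi(\gamma_{\bk}\omega)=\sum_{a\in\Z^d}\lambda_{\bk,a}(\omega(a)),
 \qquad\lambda_{\bk,a}\in V^*,
\]
where $\lambda_{\bk,a}=0$ unless $a_j\leq k_j$ for all $j$. Moreover, $\lambda_{\bk,\bk}$ is a tensor product of nonzero rows, so it is nonzero.

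Consider a nontrivial linear combination of these $n^d$ functionals, and let $\bk$ be the lexicographically largest index with nonzero coefficient. No other term involves $\omega(\bk)$, so the combination is nonzero. The functionals are therefore linearly independent. Their joint distribution under $\nu$ is uniform, which is \eqref{eq:independent}.
\end{proof}

\subsection{Paths avoiding a small set}

The following pruning argument is familiar from invariant percolation on trees \cite{Haggstrom}.

\begin{lemma}\label{lem:pruning}
Let $W\subseteq\Omega$ be Borel and let $j\in[d]$. There is a Borel set $W'\subseteq W$ with $\nu(\Omega\setminus W')\leq4\nu(\Omega\setminus W)$ such that, for each $\omega\in W'$, at least two letters $s\in\Sigma_j$ satisfy $s\omega\in W'$.
\end{lemma}
\begin{proof}
Put $U_0=\Omega\setminus W$. Recursively, let $D_p$ consist of the points $\omega\notin U_p$ for which at least two letters $s\in\Sigma_j$ satisfy $s\omega\in U_p$, and put $U_{p+1}=U_p\cup D_p$. Define
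\[
 b(U)=\sum_{s\in\Sigma_j}\nu\{\omega\in U:s\omega\notin U\}.
\]
Each $s$ is a measure-preserving involution, so
$\nu\{\omega\in U_p:s\omega\in D_p\}=\nu\{\omega\in D_p:s\omega\in U_p\}$. It follows that
\begin{align*}
 b(U_{p+1})
 &\leq b(U_p)-\sum_{s\in\Sigma_j}\nu\{\omega\in D_p:s\omega\in U_p\}
   +\sum_{s\in\Sigma_j}\nu\{\omega\in D_p:s\omega\notin U_p\}\\
 &\leq b(U_p)-2\nu(D_p)+\nu(D_p).
\end{align*}
Thus $\sum_p\nu(D_p)\leq b(U_0)\leq3\nu(U_0)$. Take $W'=\Omega\setminus\bigcup_pU_p$. If two letters carried a point of $W'$ outside $W'$, they would carry it into a common $U_p$. That point would then belong to $D_p$, which is impossible.
\end{proof}

\begin{lemma}\label{lem:combs}
For every Borel set $W\subseteq\Omega$ there is a Borel set $W^*\subseteq W$ with
\[
 \nu(\Omega\setminus W^*)\leq4^d\,\nu(\Omega\setminus W)
\]
and the following property. For every $\omega\in W^*$ and $n\geq1$, there is an $n$-comb such that the paths of all its branches from $\omega$ lie in $W$.
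\end{lemma}
\begin{proof}
Put $W_{d+1}=W$. For $j=d,\ldots,1$, obtain $W_j\subseteq W_{j+1}$ by applying Lemma~\ref{lem:pruning} to $W_{j+1}$ and $\Sigma_j$. Set $W^*=W_1$.

From every point of $W_j$ there is a reduced word of length $n$ over $\Sigma_j$ whose path stays in $W_j$, because at each step one of the two available letters differs from the preceding letter. Choose $w_\varnothing$ in this way at $\omega$. Every point of its path lies in $W_1\subseteq W_2$, so we may choose $w_{k_1}$ in the same way at the point reached after $k_1$ letters. Continuing through $j=d$ gives the comb.
\end{proof}

\section{A family of Toeplitz subshifts}\label{sec:toeplitz}

This section proves the lower bound. It applies to all \emph{automorphisms} of a full shift, that is, to all homeomorphisms commuting with the shift.

\begin{theorem}\label{thm:storage}
Let $A$ be finite and $d\geq1$. There is an injective Borel map $x\mapsto Y_x$ from $A^{\Z^d}$ to $\Tp_{d+1}$ such that $Y_{\Phi x}$ is conjugate to $Y_x$ for every $x$ and every automorphism $\Phi$ of $A^{\Z^d}$.
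\end{theorem}

Put $D=d+1$. We call elements of $\Z^D$ \emph{sites} and elements of $\Z^d$ \emph{addresses}.

\subsection{Periodic sets with bounded overlap}

We first choose the set of sites at which each value $x(a)$ will be stored.

\begin{lemma}\label{lem:addresses}
There are nonempty sets $T_a\subseteq\Z^D$, for $a\in\Z^d$, and a constant $K$ with the following properties. Here $\Addr(z)=\{a:z\in T_a\}$.
\begin{enumerate}[label=(\roman*)]
\item $|\Addr(z)|\leq K$ for every site $z$.
\item If $|a-b|\leq1$, every point of $T_a$ is within distance $2$ of a point of $T_b$.
\item The array $\Addr$ is dyadically regular.
\item If $|a|=2^{k+1}$ with $k\geq0$, then $T_a$ is a coset of $2^{k+1}\Z^D$.
\end{enumerate}
\end{lemma}

\begin{proof}
We construct sets $T'_a$ satisfying (i), (ii) and (iv), and then translate them to obtain (iii).

For $k\geq0$, let
\[
 Q_k=\{c\in\Z^D:c_i\equiv2^k\pmod{2^{k+1}}\text{ for all }i\}.
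\]
For each $c\in Q_k$ there is a unique $\delta(c)\in\{-1,1\}^D$ with $c+2^k\delta(c)\in Q_{k+1}$. It depends only on $c$ modulo $2^{k+2}$, and every point of $Q_{k+1}$ arises in this way. Say that an integer $r\geq2$ has \emph{scale} $k$ if $2^{k+1}\leq r<2^{k+2}$. For such $r$, put
\begin{equation}\label{eq:centres}
 j(r)=\min\{r-2^{k+1},2^k\},\qquad
 C_r=\{c+j(r)\delta(c):c\in Q_k\}.
\end{equation}
Put $C_0=C_1=Q_0$. As $r$ runs through scale $k$, the set $C_r$ starts at $Q_k$, moves by unit diagonal steps to $Q_{k+1}$, and then stays there. In particular, $C_r$ and $C_{r+1}$ have Hausdorff distance at most $1$ for every $r\geq0$. Define
\begin{equation}\label{eq:sheets}
 T'_a=C_{|a|}+(a,0).
\end{equation}
Properties (ii) and (iv) hold for these sets. We give an address $a$ with $|a|\geq2$ the scale of $|a|$. If $a$ has scale $k$, then $T'_a$ is invariant under $2^{k+2}\Z^D$. If $|a|\leq1$, it is invariant under $2\Z^D$.

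To bound the overlaps, consider the following $3d+1$ linear forms on $\Z^D$:
\begin{equation}\label{eq:forms}
 z_D,\qquad z_i+mz_D\quad(1\leq i\leq d,\ m\in\{-2,0,2\}).
\end{equation}
We claim that
\begin{equation}\label{eq:valuation}
 \begin{gathered}
 \text{if $a$ has scale $k$ and $z\in T'_a$, then one of the forms \eqref{eq:forms}}\\
 \text{has $2$-adic valuation $k$ or $k+1$ at $z$.}
 \end{gathered}
\end{equation}
Write
\begin{equation}\label{eq:site}
 z=c+j\delta+(a,0),\qquad c\in Q_k,\quad \delta=\delta(c),\quad j=j(|a|).
\end{equation}
If $j=2^k$, then $z_D$ is a coordinate of a point of $Q_{k+1}$ and has valuation $k+1$. Otherwise $|a|=2^{k+1}+j$. Choose $i\leq d$ and $\eta\in\{-1,1\}$ with $a_i=\eta|a|$, and put $m=-\delta_D(\delta_i+\eta)\in\{-2,0,2\}$. The terms containing $j$ cancel, and we obtain
\[
 z_i+mz_D=c_i+\eta2^{k+1}+mc_D\equiv2^k\pmod{2^{k+1}}.
\]
This proves \eqref{eq:valuation}.

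It follows that the addresses $a$ with $z\in T'_a$ and $|a|\geq2$ belong to at most $2(3d+1)$ scales. Fix one of these scales $k$. In \eqref{eq:site} we have $|z-c|\leq5\cdot2^k$, which leaves at most $6^D$ choices of $c\in Q_k$. Given $c$, the last coordinate of \eqref{eq:site} determines $j$, and the other coordinates then determine $a$. Hence (i) holds for the sets $T'_a$ with
\[
 K=3^d+(6d+2)6^D.
\]

We now translate by the $2$-adic vector $(1/7,\ldots,1/7)$. Explicitly, let $\one=(1,\ldots,1)\in\Z^D$ and choose integers $\theta_k$ with $7\theta_k\equiv1\pmod{2^{k+2}}$. Put
\[
 T_a=T'_a-\theta_k\one,
\]
where $k$ is the scale of $a$, or $k=0$ if $|a|\leq1$. By periodicity, replacing $\theta_k$ by $\theta_{k'}$ with $k'\geq k$ does not change this set. Any finite family of the sets $T_a$ is therefore a common translate of the corresponding sets $T'_a$. This preserves (i), (ii) and (iv).

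For a form $\lambda$ in \eqref{eq:forms}, put $\widetilde\lambda(z)=7\lambda(z)+\lambda(\one)$. This integer is never zero, because $\lambda(\one)\in\{-1,1,3\}$. Moreover,
\[
 \widetilde\lambda(z)\equiv7\lambda(z+\theta_k\one)\pmod{2^{k+2}}.
\]
By \eqref{eq:valuation}, if $a$ has scale $k$ and $z\in T_a$, then some $\widetilde\lambda(z)$ has valuation $k$ or $k+1$.

Suppose that $M\geq1$ and that none of the integers $\widetilde\lambda(z)$ is divisible by $2^M$. The same is then true throughout $z+2^{M+1}\Z^D$. Every set $T_a$ meeting this coset has $|a|\leq1$ or scale at most $M-1$, so it is invariant under $2^{M+1}\Z^D$. Hence $\Addr$ is constant on the coset. Each site satisfies the supposition for all large $M$. Since each $\widetilde\lambda$ has an odd coefficient, the proportion of cosets that fail it is at most $(3d+1)2^{-M}$. This proves (iii).
\end{proof}

\subsection{Registers and conjugacies}

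\begin{proof}[Proof of Theorem~\ref{thm:storage}]
At each site $z$, list $\Addr(z)$ in lexicographic order. A \emph{register} is a pair $(z,i)$ with $1\leq i\leq|\Addr(z)|$. Its address is the $i$th member of this list.

Let $(z,i)$ have address $a$, and let $v$ be one of the $2d$ signed unit vectors of $\Z^d$. By Lemma~\ref{lem:addresses}(ii), there is a register $(z+u,i')$ with address $a+v$ and $|u|\leq2$. The lexicographically first such pair $(u,i')$ is the \emph{$v$-pointer} of $(z,i)$.

For $x\in A^{\Z^d}$, define $y_x(z)$ to be the list which records, for each register at $z$,
\begin{enumerate}
\item whether its address is $0$, in which case we call it \emph{marked};
\item its $2d$ pointers;
\item its \emph{value} $x(a)$, where $a$ is its address.
\end{enumerate}
The addresses themselves are not recorded. By Lemma~\ref{lem:addresses}(i), these lists belong to a finite alphabet depending only on $d$ and $A$. For fixed $x$, the symbol $y_x(z)$ is a function of the values of $\Addr$ within distance $2$ of $z$. Thus $y_x$ is dyadically regular. Let $Y_x$ be its orbit closure. By Proposition~\ref{prop:toeplitz}, it is a uniquely ergodic Toeplitz subshift of zero entropy.

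For each $b\in\Z^d$, fix a sequence of signed unit vectors with sum $b$. To \emph{follow $b$} from a register means to follow the corresponding sequence of pointers. This operation inspects a finite window whose size depends only on $b$, so it is defined at every register of every point of $Y_x$. In $y_x$, it leads from a register with address $a$ to a register with address $a+b$.

The occurrence of a given pattern in $y_x$ is an open condition on $x$. Hence $x\mapsto Y_x$ is Borel. In $y_x$, following $b$ from any marked register leads to the value $x(b)$. This is a condition on finite windows, so it holds in every point of $Y_x$. Marked registers occur because $T_0\ne\varnothing$. Therefore $Y_x$ determines $x$, and the map is injective.

Next we check freeness. A site belongs to $T_a$ exactly when, in $y_x$, following $-a$ from one of its registers leads to a marked register. Applying this local test to the points of $Y_x$ gives a continuous equivariant map onto the finite set of translates of $T_a$. Take $|a|=2^{k+1}$. By Lemma~\ref{lem:addresses}(iv), every stabilizer in $Y_x$ is contained in $2^{k+1}\Z^D$. As $k$ is arbitrary, $Y_x$ is free.

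Finally, let $\Phi$ be an automorphism given by a block code $c$ of radius $r$. Define a block map $\Psi$ on $Y_x$ as follows. It leaves marks and pointers unchanged. From each register it follows every $b\in B_r$, collects the resulting values into a pattern on $B_r$, and replaces the value of that register by the image of this pattern under $c$. At a register of $y_x$ with address $a$, the collected pattern is $(\sigma^ax)|_{B_r}$. Hence
\[
 \Psi(y_x)=y_{\Phi x}.
\]
The same construction for $\Phi^{-1}$ gives a block map $\Psi'$ on $Y_{\Phi x}$ with $\Psi'(y_{\Phi x})=y_x$. Both composites are continuous and fix a dense orbit pointwise, so they are identities. Thus $\Psi$ is a conjugacy from $Y_x$ to $Y_{\Phi x}$.
\end{proof}

Taking $A=V$ and restricting to $\Omega'$ proves Theorem~\ref{thm:separation}(i), since every element of $\Gamma_d$ is an automorphism of $V^{\Z^d}$.

\section{Recovering coordinates from one pattern}\label{sec:recovery}

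\subsection{The upper bound}

We prove Theorem~\ref{thm:separation}(ii). Suppose that $\omega\mapsto X_\omega$ is a weak reduction from $F_d$ to $\approx_d$. We first describe this map by finite data on a set of large measure.

By the Lusin--Novikov theorem \cite{Kechris}, there is a Borel function $\ell:\Omega'\to\N$ such that $\omega\mapsto(X_\omega,\ell(\omega))$ is injective. For $s\in\Sigma$, let $c_s(\omega)$ be the first block code, in a fixed enumeration, that maps $X_\omega$ onto $X_{s\omega}$. Put
\begin{equation}\label{eq:instructions}
 \tau(\omega)=\Bigl(\varphi(\omega),\ \bigl(c_s(\omega),\ell(s\omega)\bigr)_{s\in\Sigma}\Bigr).
\end{equation}
This is a Borel function with countably many values.

The countable partitions of $\Omega'$ according to $(L_m(X_\omega),\ell(\omega))$ become finer as $m$ increases, and together they separate points. They therefore generate the Borel sets. Put $\varepsilon=4^{-d-1}$. There are $m$ and a function $\Theta$ such that
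\begin{equation}\label{eq:finite-description}
 \tau(\omega)=\Theta\bigl(L_m(X_\omega),\ell(\omega)\bigr)
\end{equation}
outside a set of measure less than $\varepsilon$.

By \eqref{eq:recurrence}, we can then choose an integer $R\geq\max\{m,1\}$ such that the following hold outside another set of measure less than $\varepsilon$.
\begin{enumerate}[label=(\alph*)]
\item $X_\omega\subseteq\{0,\ldots,R\}^{\Z^d}$ and $\ell(\omega)\leq R$.
\item Each code $c_s(\omega)$ has radius at most $R$.
\item Every pattern in $L_R(X_\omega)$ contains a translate of every pattern in $L_m(X_\omega)$.
\end{enumerate}
Let $W\subseteq\Omega'$ be the Borel set on which \eqref{eq:finite-description} and (a)--(c) all hold. Then $\nu(\Omega\setminus W)<2\varepsilon$. The set $W^*$ supplied by Lemma~\ref{lem:combs} therefore has measure at least $1/2$.

\begin{lemma}\label{lem:decoder}
There is a function $\Dec$, with values in $\F_q$, such that
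\[
 \Dec(P,\ell(\omega),w)=\varphi(w\omega)
\]
whenever $w$ is a word of length $p$ over $\Sigma$ whose path from $\omega$ lies in $W$, and $P\in L_N(X_\omega)$ with $N\geq(p+1)R$.
\end{lemma}

\begin{proof}
Let $P$ be any pattern on $B_N$, let $l\in\N$, and let $w=(s_1,\ldots,s_p)$. Put $P_0=P$ and $l_0=l$. Suppose that a pattern $P_i$ on $B_{N-iR}$ and an integer $l_i$ have been defined. Let $\mathcal L_i$ be the set of patterns on $B_m$ that have a translate inside $P_i$, and write
\[
 \Theta(\mathcal L_i,l_i)=\bigl(b,(c_s,l'_s)_{s\in\Sigma}\bigr).
\]
If $i=p$, set $\Dec(P,l,w)=b$. Otherwise apply $c_{s_{i+1}}$ to $P_i$, restrict the result to $B_{N-(i+1)R}$, and call it $P_{i+1}$. Put $l_{i+1}=l'_{s_{i+1}}$. If some step cannot be carried out, set $\Dec(P,l,w)=0$. This definition does not refer to $\omega$.

Now assume the hypotheses of the lemma, take $l=\ell(\omega)$, and write $\omega_i=s_i\cdots s_1\omega$. We show by induction that
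\[
 P_i\in L_{N-iR}(X_{\omega_i}),\qquad l_i=\ell(\omega_i)\qquad(0\leq i\leq p).
\]
This holds for $i=0$. If it holds for $i$, then $N-iR\geq R$ and (c) give $\mathcal L_i=L_m(X_{\omega_i})$. By \eqref{eq:finite-description},
\[
 \Theta(\mathcal L_i,l_i)=\tau(\omega_i).
\]
When $i<p$, the next code therefore maps $X_{\omega_i}$ onto $X_{\omega_{i+1}}$ and has radius at most $R$, and the next integer is $\ell(\omega_{i+1})$. This completes the induction. When $i=p$, the first entry of $\tau(\omega_p)$ is $\varphi(w\omega)$.
\end{proof}

Let $n$ be large and put $N=(dn+1)R$. Fix a pattern $P$ on $B_N$. Suppose that $\omega\in W^*$ and $P\in L_N(X_\omega)$. By Lemmas~\ref{lem:combs} and~\ref{lem:decoder}, there are an integer $l\leq R$ and an $n$-comb such that
\begin{equation}\label{eq:decoded}
 \varphi(\gamma_{\bk}\omega)=\Dec(P,l,\gamma_{\bk})\qquad\text{for all }\bk\in[n]^d.
\end{equation}
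Once $l$ and the comb are fixed, the right-hand sides do not depend on $\omega$. By Lemma~\ref{lem:independent}, the equations \eqref{eq:decoded} then define a set of measure $q^{-n^d}$, and there are at most $4^{n^d}$ combs. Since $q\geq5$,
\begin{equation}\label{eq:rare}
 \nu\{\omega\in W^*:P\in L_N(X_\omega)\}\leq(R+1)(4/5)^{n^d}.
\end{equation}

Apply Lemma~\ref{lem:shared} to the normalized restriction of $\nu$ to $W^*$. By (a), the subshifts concerned share a finite alphabet. The bound \eqref{eq:rare} holds for every $P$, so $m_N\leq2(R+1)(4/5)^{n^d}$ when $N=(dn+1)R$. Hence
\[
 \liminf_{N\to\infty}N^{-d}\log m_N\leq-\frac{\log(5/4)}{(dR)^d}<0.
\]
This contradicts Lemma~\ref{lem:shared} and completes the proof of Theorem~\ref{thm:separation}.

\subsection{Comparison of dimensions}

It remains to give the reductions in the increasing direction. Fix an infinite, uniquely ergodic Toeplitz $\Z$-subshift $T$. For $X\in\Min_d$, let $X\boxtimes T$ consist of the arrays
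\[
 (z,h)\longmapsto(x(z),t(h)),\qquad(z,h)\in\Z^d\times\Z,
\]
with $x\in X$ and $t\in T$. We code pairs of symbols by natural numbers. As a dynamical system, $X\boxtimes T$ is $X\times T$ with the product action of $\Z^d\times\Z$.

\begin{lemma}\label{lem:product}
The map $X\mapsto X\boxtimes T$ is an injective Borel reduction from $\cong_d$ to $\cong_{d+1}$, and also from $\approx_d$ to $\approx_{d+1}$. It preserves each of the properties free, uniquely ergodic, Toeplitz, and zero entropy.
\end{lemma}
\begin{proof}
The product action is minimal. The sets $L_n(X)$ and $L_n(X\boxtimes T)$ determine each other, so the map is Borel and injective. A factor map or conjugacy $X\to Y$ extends by the identity on $T$.

Conversely, the minimal subsets for the subgroup $\Z^d\times\{0\}$ are the sets $X\times\{t\}$. A factor map $X\boxtimes T\to Y\boxtimes T$ carries such a set onto some $Y\times\{t'\}$. It thus induces a factor map $X\to Y$, which is injective if the original map is injective.

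Freeness and the Toeplitz property pass directly to the product. Suppose that $X$ has a unique invariant probability measure $\mu_X$, and let $\mu$ be invariant on $X\times T$. For Borel $B\subseteq T$, the measure $\mu(\,\cdot\times B)$ is a multiple of $\mu_X$. Hence $\mu$ is the product of $\mu_X$ with the unique invariant measure of $T$. Finally, $\log|L_n(X\boxtimes T)|=O(n^d)$, so the product has zero entropy.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:consequences}]
Fix a selection of the four properties, and let $\mathcal C_d$ be the class of minimal $\Z^d$-subshifts having them. Then $\Tp_d\subseteq\mathcal C_d\subseteq\Min_d$. Let $G_d$ denote the restriction to $\mathcal C_d$ of $\cong_d$ or of $\approx_d$, with the same choice for all $d$. Lemma~\ref{lem:product} gives $G_d\leq_BG_{d+1}$.

By Theorem~\ref{thm:separation}(i), there is a weak reduction from $F_d$ to $G_{d+1}$. The inclusion of $\mathcal C_d$ in $\Min_d$ is a weak reduction from $G_d$ to $\approx_d$. If $G_{d+1}\leq_BG_d$, composing these three maps would contradict Theorem~\ref{thm:separation}(ii). This proves Corollary~\ref{cor:consequences}(i). The empty selection gives Theorem~\ref{thm:main}.

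For (ii), take $d=1$ in Section~\ref{sec:linear}. The group $\Gamma_1$ is a free product of three groups of order two, so it is nonamenable. The group $\Gamma_1\times\Z$ acts freely on $\Omega'$ and preserves $\nu$. Its orbit relation is not treeable, by Proposition~\ref{prop:treeable}. All its elements are automorphisms of the full shift $\Omega$. Theorem~\ref{thm:storage} and Lemma~\ref{lem:product} therefore give an injective Borel homomorphism from this orbit relation to conjugacy on $\Tp_d$, for every $d\geq2$. Its image is Borel. Conjugacy on this image is not treeable, by the observation following Proposition~\ref{prop:treeable}.

For (iii), let $d'<d$. Theorem~\ref{thm:separation}(i) and Lemma~\ref{lem:product} give a weak reduction from $F_{d'}$ to $\approx_d$. A weak reduction from $F_d$ to $F_{d'}$ would again contradict Theorem~\ref{thm:separation}(ii).
\end{proof}

\section{Limitations}

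Our results separate the relations $\cong_d$ but do not identify any of them with a previously studied relation. In particular, they do not decide whether $\cong_1$ is hyperfinite, since the construction of Section~\ref{sec:toeplitz} needs at least two dimensions. That construction also uses the linear geometry of $\Z^{d+1}$. We do not know whether the complexity of conjugacy for minimal subshifts determines the growth degree of an arbitrary finitely generated nilpotent group.

\end{document}
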